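\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RS}{\hat{\mathbb{C}}}
\newcommand{\tr}{\mathcal{L}}
\newcommand{\Crit}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Limit periodicity for real Julia sets]
{Limit periodicity of Jacobi matrices for real polynomial Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

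\begin{abstract}
We prove that the Jacobi matrix of the equilibrium measure on a real polynomial Julia set is limit periodic whenever the Julia set is not an interval, which solves Bellissard's problem for all expanding polynomials. The proof writes the adjoint of the transfer operator as a weighted composition operator and controls the resulting renormalization by a Markov chain.
\end{abstract}

\maketitle

\section{Introduction}

Polynomial dynamics is one of the few sources of almost periodic operators that obey an exact renormalization. Let $T$ be a real polynomial of degree $d\geq2$ whose Julia set $E$ is real, and let $\mu$ be the equilibrium measure of $E$. The monic orthogonal polynomials of $\mu$ satisfy
\begin{equation}\label{eq:rec}
P_{k+1}(z)=(z-b_k)P_k(z)-a_k^2P_{k-1}(z),\qquad a_0=0,\quad a_k>0\ (k\geq1).
\end{equation}
The Jacobi matrix $J(\mu)$ has diagonal entries $b_0,b_1,\ldots$ and off-diagonal entries $a_1,a_2,\ldots$. It is called \emph{limit periodic} if it is a norm limit of periodic Jacobi matrices.

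Limit periodicity was discovered in the 1980s for certain quadratic maps and rescaled Chebyshev polynomials, by means of explicit recurrences \cite{BBM,BGH}. Bellissard's problem asks whether it holds for every expanding polynomial with real Julia set; see \cite{BGVY,PVY1}. Peherstorfer, Volberg and Yuditskii \cite{PVY1} proved it when the critical values are sufficiently far from $E$. For general expanding polynomials they obtained a uniform Lipschitz estimate \cite{PVY2}, which falls short of the contraction that is needed. More recently, Eichinger, Luki\'c and Yuditskii \cite{ELY} showed that for $z^2-\lambda$ with $\lambda$ large no operator in the hull has an eigenvalue. To our knowledge, both questions have remained open in general.

We start from the idea by which Bandtlow, Just and Slipantschuk \cite{BJS} computed the spectra of transfer operators for Blaschke products. They use the Cauchy kernel to identify linear functionals with holomorphic functions on complementary invariant regions. The adjoint of the transfer operator is then made up of composition operators, which are controlled by their attracting fixed points. For Ruelle operators of polynomials this duality goes back to \cite{LSY}. In our setting the invariant region is the complement of the convex hull of $E$, and the attracting fixed point is $\infty$. The duality yields a description of the blocks of $J(\mu)$, known from \cite{BGVY,PVY1}. The new step is to rewrite it as a system of $d$ maps acting on the ratios $P_{k+1}/P_k$, one map for each $d$-adic digit of $k$. These maps are quotients of order-preserving homogeneous functions, so their linearizations are Markov operators. Contraction then follows from a coupling argument, with no assumption on the size of the critical values.

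The main result (Theorem~\ref{thm:main}) says that, unless $E$ is an interval, $a_k$ and $b_k$ extend continuously to the $d$-adic integers. Thus
\[ J(\mu)\text{ is limit periodic}\iff E\text{ is not an interval}. \]
This includes polynomials with critical points on $E$. If $T$ is expanding, then in addition
\[ |a_{k+sd^n}-a_k|+|b_{k+sd^n}-b_k|\leq C\theta^n\qquad(k,s,n\geq0) \]
for some $\theta<1$, and every operator in the hull has purely singular continuous spectrum.

Sections~\ref{sec:OP} and~\ref{sec:Julia} collect facts on orthogonal polynomials and real Julia sets. In Section~\ref{sec:Adjoint} we derive the renormalization from the adjoint operator, and in Section~\ref{sec:Contr} we show that it contracts. Section~\ref{sec:Crit} deals with critical points on $E$. The main theorem is proved in Section~\ref{sec:Main}.

\section{Orthogonal polynomials}\label{sec:OP}

Unless stated otherwise, measures are finite, positive and compactly supported in $\R$. We write $\hat\sigma(z)=\int(z-x)^{-1}\dd\sigma(x)$ for the Cauchy transform, and $\sigma(x)$ for the mass of a point $x$.

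\begin{defn}
If the support of $\sigma$ has more than $k$ points, let
\[ h_k(\sigma)=\min\Big\{\int q^2\,\dd\sigma: q\text{ real and monic of degree }k\Big\}, \]
and let $P_k=P_k(\cdot\,;\sigma)$ be the minimizer. We put $h_{-1}=1$. If the support has exactly $k$ points, $P_k$ is the monic polynomial of degree $k$ vanishing on it. If the support is infinite, we write
\[ R_k=R_k(\cdot\,;\sigma)=P_{k+1}/P_k,\qquad H_k^\sigma=|R_k|. \]
\end{defn}

The following facts are classical; see \cite[Chapters II and III]{Szego}. The recurrence \eqref{eq:rec} holds with $a_k^2=h_k/h_{k-1}$ for $k\geq1$. For $k\geq0$ the function $h_k$ is increasing and homogeneous of degree one in $\sigma$. For bounded $f$ the minimum property gives
\begin{equation}\label{eq:var}
\frac{\dd}{\dd t}\Big|_{t=0}\log h_k(e^{tf}\sigma)=\frac1{h_k(\sigma)}\int fP_k^2\,\dd\sigma .
\end{equation}
If the support has more than $k$ points, the zeros of $P_k$ are simple and lie in the interior of its convex hull, and a point of the support lies strictly between any two of them.

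Suppose that $\sigma$ has infinite support in $I=[-\xi,\xi]$. For real $w$ with $|w|\geq\xi$, the number $R_k(w)$ has the sign of $w$, and Christoffel's formula reads
\begin{equation}\label{eq:chr}
P_k(z;|w-\cdot|\sigma)=\frac{P_{k+1}(z)-R_k(w)P_k(z)}{z-w},\qquad
H_k^\sigma(w)=\frac{h_k(|w-\cdot|\sigma)}{h_k(\sigma)} .
\end{equation}
In particular,
\begin{equation}\label{eq:adm}
H_k^\sigma(w)>0,\qquad |w|-\xi\leq H_k^\sigma(w)\leq|w|+\xi .
\end{equation}
By interlacing, $1/R_k$ is the Cauchy transform of a probability measure on $I$. Hence the functions
\begin{equation}\label{eq:normal}
z/R_k(z)=1+b_kz^{-1}+(b_k^2+a_k^2)z^{-2}+\cdots
\end{equation}
form a normal family on $\RS\setminus I$.

We shall also need measures with weights of very different sizes.

\begin{lem}\label{lem:finite}
Let $\omega$ and $\omega_n$ be measures with the same finite support $X$, and let $0\leq i<|X|$.
\begin{enumerate}[(a)]
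\item $h_i(\omega)$ is comparable to the $(i+1)$-th largest weight of $\omega$, with constants depending only on $X$.
\item $h_{|X|-1}(\omega)^{-1}=\sum_{x\in X}\omega(x)^{-1}\prod_{y\in X\setminus\{x\}}(x-y)^{-2}$.
\item Let $X=X'\sqcup X''$, $p=|X'|$ and $\pi(z)=\prod_{x\in X'}(z-x)$. Suppose that $\gamma_n\to0$, $\omega_n|_{X'}\to\omega'$ and $\gamma_n^{-1}\omega_n|_{X''}\to\omega''$, where all limiting weights are positive. Then $h_i(\omega_n)\to h_i(\omega')$ if $i<p$, and $\gamma_n^{-1}h_i(\omega_n)\to h_{i-p}(\pi^2\omega'')$ if $i\geq p$.
\end{enumerate}
\end{lem}

\begin{proof}
Heine's formula gives $h_i=\Delta_{i+1}/\Delta_i$, where
\[ \Delta_i(\omega)=\sum_{Y\subset X,\ |Y|=i}\ \prod_{y\in Y}\omega(y)\prod_{\{y,y'\}\subset Y}(y-y')^2 . \]
This is comparable to the product of the $i$ largest weights, which proves (a). Part (b) is the case $i=|X|-1$ of the formula. In (c) we have $\Delta_i(\omega_n)\to\Delta_i(\omega')$ for $i\leq p$, and $\gamma_n^{p-i}\Delta_i(\omega_n)\to\Delta_p(\omega')\Delta_{i-p}(\pi^2\omega'')$ for $i\geq p$.
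\end{proof}

\section{Real Julia sets and transfer operators}\label{sec:Julia}

Let $T$ be a real polynomial of degree $d\geq2$ with Julia set $E\subset\R$. Let $I$ be the convex hull of $E$ and $\Crit$ the set of critical points of $T$. We call $T$ \emph{expanding} if $\Crit\cap E=\emptyset$.

All preimages of a point of $E$ are real. Taking a point of $E$ which is not a critical value, we see that the critical points are real, simple and interior to $I$, so that $T$ has $d$ intervals of monotonicity. The image of each of these closed intervals contains both endpoints of $I$. Therefore
\[ T^{-1}(I)\subset I,\qquad T(\partial I)\subset\partial I, \]
and no critical value is interior to $I$. In particular, $T$ maps $\RS\setminus I$ into itself. If $g$ is the Green function of this domain with pole at $\infty$, the maximum principle gives
\begin{equation}\label{eq:green}
g\circ T\geq d\cdot g .
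\end{equation}
Thus $E=\bigcap_nT^{-n}(I)$. If all critical values lie in $\partial I$, then $T^{-1}(I)=I=E$. In that case $\mu$ is an arcsine law, so $a_1=\sqrt2\,a_2$ and $a_k=a_2$ for $k\geq2$, and $J(\mu)$ is not limit periodic.

From now on we assume that $E$ is not an interval, and we fix $c_0\in\Crit$ with $T(c_0)\notin I$. The conclusions of Theorem~\ref{thm:main} are unaffected by real affine conjugacy and by passing to an iterate. Replacing $T$ by $T^2$ and conjugating, we may assume that $T$ is monic and $I=[-\xi,\xi]$. Then $T(\xi)=\xi$. After squaring once more, the set
\[ Z=T(\Crit)\cap\partial I \]
satisfies $T(Z)\subset Z$. Note that $T$ is expanding if and only if $Z=\emptyset$.

\begin{nota}
Let $r$ be the smallest modulus of a critical value outside $I$, and put
\[ S=Z\cup\{w\in\R:|w|\geq r\},\qquad \bar S=S\cup\{\infty\}. \]
Points of $\bar S\setminus Z$ are called \emph{outer}. The letter $C$ denotes positive constants depending only on $T$, and $x\asymp y$ means $C^{-1}y\leq x\leq Cy$.
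\end{nota}

By \eqref{eq:green} we have $T(S)\cup T(\Crit)\subset S$, and
\begin{equation}\label{eq:escape}
|T(w)|\geq|w|,\qquad \log|T^n(w)|\geq C^{-1}d^n-C\qquad(w\text{ outer}).
\end{equation}

\begin{defn}
The \emph{transfer operator} of $T$ is
\[ (\tr f)(x)=\frac1d\sum_{T(z)=x}f(z)\qquad(f\in C(I)), \]
where preimages are counted with multiplicity. Its adjoint $\tr^*$ acts on signed measures on $I$.
\end{defn}

The equilibrium measure $\mu$ has support $E$ and satisfies $\tr^*\mu=\mu$; see \cite{Brolin}.

\section{Adjoint operator and renormalization}\label{sec:Adjoint}

Under the Cauchy transform, $\tr^*$ becomes a weighted composition operator on $\RS\setminus I$.

\begin{lem}\label{lem:adj}
For every signed measure $\sigma$ on $I$,
\begin{equation}\label{eq:adj}
\widehat{\tr^*\sigma}=\frac{T'}{d}\cdot\hat\sigma\circ T .
\end{equation}
If $\sigma$ is a probability measure with infinite support, then
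\[ P_{ds}(\cdot\,;\tr^*\sigma)=P_s(\cdot\,;\sigma)\circ T,\qquad h_{ds}(\tr^*\sigma)=h_s(\sigma). \]
\end{lem}

\begin{proof}
The logarithmic derivative of $T(z)-x$ shows that $\tr$ maps the function $(z-\cdot)^{-1}$ to $T'(z)/\big(d\,(T(z)-\cdot)\big)$. This gives \eqref{eq:adj}. Expanding at $z=\infty$, we see that $\tr$ maps polynomials of degree less than $d$ to constants. Since $\tr(q\cdot f\circ T)=f\cdot\tr q$, it maps polynomials of degree less than $ds$ to polynomials of degree less than $s$. The remaining assertions follow.
\end{proof}

We next define the maps which recover the orthogonal polynomials of all intermediate degrees.

\begin{defn}\label{def:Phi}
A function $H\colon S\to(0,\infty)$ is \emph{admissible} if $|w|-\xi\leq H(w)\leq|w|+\xi$ for all $w\in S$. For such $H$ and $w\in S$, set
\[ \beta=\sum_{c\in\Crit}\frac{d\cdot H(T(c))}{|T''(c)|}\,\delta_c,\qquad
\omega_w=\frac{d\cdot H(T(w))}{|T'(w)|}\,\delta_w+\sum_{c\in\Crit}\frac{\beta(c)}{|w-c|}\,\delta_c , \]
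and
\[ (\Phi_jH)(w)=\frac{h_j(\omega_w)}{h_{j-1}(\beta)}\qquad(0\leq j<d). \]
We write $\pi_j=P_j(\cdot\,;\beta)$.
\end{defn}

\begin{lem}\label{lem:ger}
For $1\leq j<d$, the number $\rho=\sgn(w)(\Phi_jH)(w)$ satisfies
\[ P_j(\cdot\,;\omega_w)=\pi_j-\rho\,\pi_{j-1},\qquad \int\pi_j\,\dd\omega_w=\rho\int\pi_{j-1}\,\dd\omega_w . \]
\end{lem}

\begin{proof}
Let $q=P_j(\cdot\,;\omega_w)$. Since $|w-\cdot|\,\omega_w=\beta$, the polynomial $q$ is $\beta$-orthogonal to all polynomials of degree less than $j-1$. Hence $q=\pi_j-\rho\pi_{j-1}$ for some $\rho$. Pairing $q$ with the monic polynomial $(z-w)\pi_{j-1}(z)$ gives $h_j(\omega_w)=\sgn(w)\rho\,h_{j-1}(\beta)$. The last identity is $\int q\,\dd\omega_w=0$.
\end{proof}

By \eqref{eq:adm}, the functions $H_s^\sigma$ are admissible.

\begin{prop}\label{prop:ren}
Let $\sigma$ be a probability measure on $I$ with infinite support, and let $\nu=\tr^*\sigma$. For $s\geq0$ and $0\leq j<d$,
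\[ H^\nu_{ds+j}=\Phi_jH^\sigma_s\quad\text{on }S,\qquad h_{ds+j}(\nu)=h_s(\sigma)\,h_{j-1}(\beta), \]
where $\beta$ is formed from $H^\sigma_s$.
\end{prop}

\begin{proof}
The symbols $P_k,R_k,h_k,a_k,b_k$ refer to $\nu$, and a tilde marks the corresponding objects for $\sigma$. Let $B$ be the block of $J(\nu)$ with indices $ds+1,\ldots,ds+d-1$. For the moment, let $\beta$ denote $a_{ds+1}^2$ times the spectral measure of $B$ at its first basis vector, and let $\pi_j=P_j(\cdot\,;\beta)$. Then $h_{j-1}(\beta)=a_{ds+1}^2\cdots a_{ds+j}^2$, and $\pi_j$ is the solution of
\begin{equation}\label{eq:block}
y_j=(z-b_{ds+j})y_{j-1}-a_{ds+j}^2y_{j-2}\qquad(1\leq j<d)
\end{equation}
with $y_{-1}=0$ and $y_0=1$. We first identify $\beta$.

Let $Q_k$ be the Cauchy transform of $P_k\nu$. It satisfies \eqref{eq:rec} for $k\geq1$, and $P_{k+1}Q_k-P_kQ_{k+1}=h_k$. Consequently
\[ \pi_j=(P_{ds+1+j}Q_{ds}-P_{ds}Q_{ds+1+j})/h_{ds}. \]
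By Lemma~\ref{lem:adj} we have $P_{ds}\nu=\tr^*(\tilde P_s\sigma)$, so $Q_{ds}=(T'/d)\,\tilde Q_s\circ T$, and likewise with $s+1$ in place of $s$. Taking $j=d-1$, we obtain $\pi_{d-1}=T'/d$. Thus $\beta$ has support $\Crit$.

The Cauchy transforms of the measures $\pi_j\beta$ also solve \eqref{eq:block}, provided we put $y_{-1}=1$. So does $P_{ds+1+j}/P_{ds}$. Comparing initial values gives
\begin{equation}\label{eq:quot}
\frac{P_{ds+1+j}(z)}{P_{ds}(z)}=A(z)\pi_j(z)+\int\frac{\pi_j(c)}{z-c}\,\dd\beta(c)\qquad(0\leq j<d),
\end{equation}
where $A=R_{ds}-\hat\beta$. For $j=d-1$ the integral vanishes, whence
\[ A=d\cdot(\tilde R_s\circ T)/T'. \]
For $c\in\Crit$ we have $P_{ds}(c)=\tilde P_s(T(c))\neq0$. So $R_{ds}=A+\hat\beta$ has no pole at $c$, and $\beta(c)=-d\cdot\tilde R_s(T(c))/T''(c)$. As $\beta$ is positive, it is the measure of Definition~\ref{def:Phi}. The formula for $h_{ds+j}(\nu)$ follows.

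For $w\in S$, both $A(w)$ and $w-c$ have the sign of $w$. The right side of \eqref{eq:quot} at $z=w$ is therefore $\sgn(w)\int\pi_j\,\dd\omega_w$. For $j=0$ this says that $|R_{ds}(w)|=h_0(\omega_w)$. For $j\geq1$ we divide two consecutive instances of \eqref{eq:quot} and apply Lemma~\ref{lem:ger}.
\end{proof}

\section{Contraction}\label{sec:Contr}

We now linearize the maps $\Phi_j$. The general setting is that of nonlinear Perron--Frobenius theory \cite{LN}, and we combine a Lasota--Yorke inequality with Doeblin's coupling method.

Fix $j$ and an admissible $H$. For $w\in S$ define a probability vector by
\[ p(w,z)=\frac{P_j(z;\omega_w)^2\,\omega_w(z)}{h_j(\omega_w)}\qquad(z\in\{w\}\cup\Crit). \]
If $j\geq1$, let $p(\infty,c)=\pi_{j-1}(c)^2\beta(c)/h_{j-1}(\beta)$ for $c\in\Crit$, and $p(\infty,\infty)=0$. If $j=0$, let $p(\infty,c)=0$ and $p(\infty,\infty)=1$. We write $c_-$ and $c_+$ for the smallest and the largest critical point.

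\begin{lem}\label{lem:kernel}
The following hold for all admissible $H$, all $w\in S$ and $0<\eta\leq1$.
\begin{enumerate}[(a)]
\item $\sum_{c\in\Crit}|p(w,c)-p(\infty,c)|\leq C/|w|$.
\item Let $j=0$. Then $p(w,w)\geq C^{-1}$ if $w$ is outer, and $p(w,c_0)\geq C^{-1}$ if $w\in Z$.
\item If $j\geq1$ and $H\geq\eta$, then $p(\infty,c_\pm)\geq C^{-1}\eta^{2d}$.
\item For every $M$ there is $\epsilon=\epsilon(\eta,M)>0$ such that, if $H\geq\eta$ and $|w|\leq M$, then $p(w,\cdot)$ gives mass at least $\epsilon$ to each extreme point of $\{w\}\cup\Crit$, and total mass at least $\epsilon$ to any two adjacent points.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\beta(\Crit)\leq C$ and $\beta(c_0)\asymp1$. Moreover $\omega_w(w)\asymp|w|$ for outer $w$, and $\omega_w(w)\leq C$ for $w\in Z$. This proves (b), and (a) for $j=0$.

For $j\geq1$ it suffices to prove (a) for large $|w|$. The zeros of $\pi_i$ lie in $I$, and $\int\pi_i\,\dd\omega_w=\omega_w(w)\pi_i(w)+O(1/|w|)$. So Lemma~\ref{lem:ger} gives $\rho=w+O(1)$ and
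\[ p(w,c)=\frac{|\rho|}{|w-c|}\cdot\frac{\big(\pi_{j-1}(c)-\pi_j(c)/\rho\big)^2\beta(c)}{h_{j-1}(\beta)} . \]
Since $z\pi_{j-1}$ is monic, $\int\pi_j^2\,\dd\beta\leq\xi^2h_{j-1}(\beta)$. Now (a) follows from the Cauchy--Schwarz inequality.

For (c), let $x$ be a zero of $\pi_{j-1}$ and put $q=\pi_{j-1}/(z-x)$. Orthogonality gives
\[ (c_+-x)\int q^2\,\dd\beta=\int(c_+-z)q^2\,\dd\beta\geq C^{-1}\eta , \]
because $q$ is monic of degree at most $d-3$ and there are $d-2$ critical points other than $c_+$. Hence $c_+-x\geq C^{-1}\eta$. As $\beta(c_+)\geq C^{-1}\eta$ and $h_{j-1}(\beta)\leq C$, we obtain (c) for $c_+$. The argument for $c_-$ is symmetric.

Finally, $P_j(\cdot\,;\omega_w)$ vanishes neither at an extreme point nor at two adjacent points of the support of $\omega_w$. Part (d) follows by compactness, since the weights of $\omega_w$ are bounded above and below.
\end{proof}

\begin{defn}
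Let $\bar p$ be an average of the kernels $p$ over admissible functions $H$, with $j$ fixed. For bounded $u$ on $\bar S$, put
\[ (\mathcal{P}u)(w)=\sum_z\bar p(w,z)\,u(T(z)),\qquad \Psi u=\mathcal{P}u-(\mathcal{P}u)(\infty). \]
We call $\Psi$ an \emph{operator of type $j$}. It is \emph{$\eta$-regular} if every $H$ in the average satisfies $H\geq\eta$.
\end{defn}

The bounds of Lemma~\ref{lem:kernel} pass to $\bar p$. We let $\Psi$ act on functions $u$ with $u(\infty)=0$ and
\[ [u]=\sup_{w\in S}|w\,u(w)|<\infty . \]
Write $\osc u=\sup u-\inf u$, so that $|u|\leq\osc u$. Clearly $\osc\Psi u\leq\osc u$. Lemma~\ref{lem:kernel}(a) gives $|\Psi u(w)|\leq|u(T(w))|+C|w|^{-1}\osc u$. Since $|T(w)|\geq2|w|$ for large $|w|$, there is a constant $K=K(T)$ with
\begin{equation}\label{eq:LY}
[\Psi u]\leq\tfrac12[u]+K\osc u .
\end{equation}
It follows that $\Psi$ does not increase the norm
\[ \|u\|=\max\big\{\osc u,\ [u]/(4K)\big\}. \]
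For admissible $H$ and $H'$ put $\dist(H,H')=\|\log(H'/H)\|$. If $H,H'\geq\eta$, this distance is bounded in terms of $\eta$.

\begin{lem}\label{lem:interp}
Let $H,H'$ be admissible and $u=\log(H'/H)$. Then
\[ \log(\Phi_jH'/\Phi_jH)=\Psi u \]
for some operator $\Psi$ of type $j$, which is $\eta$-regular if $H,H'\geq\eta$. In particular, $\Phi_j$ does not increase $\dist$.
\end{lem}

\begin{proof}
The functions $He^{tu}$, $0\leq t\leq1$, are admissible. Differentiate $\log\Phi_j(He^{tu})$ using \eqref{eq:var}, and integrate over $t$.
\end{proof}

\begin{prop}\label{prop:contr}
For every $\lambda\in(0,1)$ there are $m\geq1$ and $\vartheta<1$ such that
\[ \|\Psi_0\Psi_1\cdots\Psi_{m-1}u\|\leq\vartheta\|u\| \]
for all $\lambda^m$-regular operators $\Psi_0,\ldots,\Psi_{m-1}$, of arbitrary types.
\end{prop}

\begin{proof}
Let $m=2n$, and let $M$ be the minimum of $|T^{n-1}(w)|$ over outer $w$. Call $w\in\bar S$ \emph{far} if $|w|\geq M$. By \eqref{eq:escape}, $M$ grows faster than any exponential in $n$. By Lemma~\ref{lem:kernel}(a) and (c), we can therefore fix $n$ such that $M\geq16K$ and, for $\lambda^m$-regular operators of non-zero type,
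\begin{equation}\label{eq:far}
\bar p(w,c_\pm)\geq C^{-1}\lambda^{2dm}\qquad(w\text{ far}).
\end{equation}

Put $v=\Psi_0\cdots\Psi_{m-1}u$. By \eqref{eq:LY}, $[v]\leq2^{-m}[u]+2K\osc u\leq3K\|u\|$. It remains to bound $\osc v$. Let $j_i$ be the type of $\Psi_i$. Consider the Markov chain $X_0,\ldots,X_m$ on $\bar S$ whose $i$-th step moves from $w$ to $T(z)$ with probability $\bar p_i(w,z)$. Up to an additive constant, $v(w)=\mathbb{E}_w\,u(X_m)$.

\emph{Case 1: $j_i=0$ for all $i\geq n$.} By Lemma~\ref{lem:kernel}(b), $X_{n+1}$ is outer with probability at least $C^{-1}$. From an outer point $w$, the chain follows the $T$-orbit of $w$ for the remaining $n-1$ steps with probability at least
\[ \prod_{i\geq0}\max\big\{C^{-1},\,1-C/|T^i(w)|\big\}. \]
By \eqref{eq:escape}, this product is bounded below. Thus $X_m$ is far with probability at least some $\epsilon_0=\epsilon_0(T)>0$, whatever the starting point. Since $|u|\leq[u]/M$ at far points,
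\[ \osc v\leq(1-\epsilon_0)\osc u+2\epsilon_0[u]/M\leq(1-\epsilon_0/2)\|u\| . \]

\emph{Case 2: $j_i\neq0$ for some $i\geq n$.} By Lemma~\ref{lem:kernel} and \eqref{eq:far}, there is $\epsilon\in(0,1)$, depending only on $T$ and $\lambda$, with the following properties.
\begin{enumerate}[(i)]
\item An outer point $w$ moves to $T(w)$ with probability at least $\epsilon$ if the step has type $0$ or $w$ is not far.
\item In a step of non-zero type, every point moves to at least one of $T(c_\pm)$ with probability at least $\epsilon$. A far point moves to each of them with probability at least $\epsilon$.
\item For $w\in Z$, any two adjacent critical points have total $\bar p_i(w,\cdot)$-mass at least $\epsilon$.
\end{enumerate}
Take two starting points. We claim that at some time the two chains both give probability at least $\epsilon^{m+1}/2$ to one and the same point. This implies $\osc v\leq(1-\epsilon^{m+1}/2)\osc u$, and finishes the proof.

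Suppose first that both starting points lie in $Z$, and that both give mass less than $\epsilon/2$ to $c_0$ in the first step. Since $Z\neq\emptyset$, there is a critical point adjacent to $c_0$. By (iii), both give it mass at least $\epsilon/2$, and the claim holds at time $1$.

In all other cases, one of the chains is at a certain outer point $w$ at a time $t\in\{0,1\}$ with probability at least $\epsilon/2$. Let $\tau$ be the first $i\geq t$ such that $j_i\neq0$ and $T^{i-t}(w)$ is far. It exists because $T^{i-t}(w)$ is far for all $i\geq n$. By (i) and (ii), at time $\tau+1$ this chain is at each of $T(c_\pm)$ with probability at least $\epsilon^{m+1}/2$. By (ii), the other chain is then at one of these points with probability at least $\epsilon/2$. This proves the claim.
\end{proof}

\section{Critical points on the Julia set}\label{sec:Crit}

In this section $H_k=H_k^\mu$, so that $H_{ds+j}=\Phi_jH_s$. Digits are taken in base $d$, with leading zeros allowed, and $\Z_d$ denotes the $d$-adic integers. If $Z\neq\emptyset$, the quantity $\gamma(H)=\inf_SH$ may be small. We first determine when this happens.

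\begin{lem}\label{lem:size}
There is $\eta_0>0$ such that the following hold for $k=ds+j$, $0\leq j<d$.
\begin{enumerate}[(a)]
\item $\gamma(H_k)\geq C^{-1}\gamma(H_s)$.
\item If $\gamma(H_k)<\eta_0$, then $j\neq0$ and there is a non-empty set $Z_*\subset Z$ with $T^{-1}(Z_*)\cap Z=Z_*$, such that exactly $j$ critical points are mapped outside $Z_*$, and
\[ H_k\asymp\gamma(H_k)\ \text{ on }Z_*,\qquad H_k\asymp1\ \text{ on }Z\setminus Z_* . \]
\item If the last digit of $k$ is $0$, or its last two digits differ, then $\gamma(H_k)\geq C^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
At outer points $H_k\geq r-\xi$, so only $w\in Z$ matters. Let $y_1\geq\cdots\geq y_{d-1}$ be the numbers $H_s(T(c))$, $c\in\Crit$. Then $y_1\asymp1$. As $T(w)\in Z$, the number $H_s(T(w))$ is one of the $y_i$. Lemma~\ref{lem:finite}(a) gives
\begin{equation}\label{eq:size}
H_k(w)\asymp\begin{cases}1&\text{if }j=0\text{ or }H_s(T(w))\geq y_j,\\ y_{j+1}/y_j&\text{otherwise.}\end{cases}
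\end{equation}
This proves (a).

If $\gamma(H_k)$ is small, then $1\leq j\leq d-2$ and $y_{j+1}/y_j\asymp\gamma(H_k)$. The set $Z_*$ of critical values at which $H_s\leq y_{j+1}$ is then contained in $Z$, and exactly $j$ critical points are mapped outside it. If $T$ fixes every point of $Z$, then $T^{-1}(Z_*)\cap Z=Z_*$. Otherwise $Z=\{\pm\xi\}$ and $T(\pm\xi)=\xi$. In that case \eqref{eq:size}, applied to the index $s$, gives $H_s(\xi)\asymp H_s(-\xi)$, which forces $Z_*=Z$ if $\eta_0$ is small. In both cases (b) follows from \eqref{eq:size}.

Part (c) is clear for $j=0$. Let $j'\neq j$ be the last digit of $s$. If $\gamma(H_s)\geq\eta_0$, we use (a). Otherwise (b) shows that $y_i\asymp1$ for $i\leq j'$ and $y_i\asymp\gamma(H_s)$ for $i>j'$. Then \eqref{eq:size} gives $H_k\asymp1$ on $Z$.
\end{proof}

Combining Lemma~\ref{lem:size}(a), Lemma~\ref{lem:interp} and Proposition~\ref{prop:contr}, we find that for each $\eta>0$ there are $m$ and $\vartheta<1$ such that
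\begin{equation}\label{eq:window}
H_s,H_{s'}\geq\eta\ \Longrightarrow\ \dist(H_{d^ms+l},H_{d^ms'+l})\leq\vartheta\dist(H_s,H_{s'})
\end{equation}
for all $0\leq l<d^m$.

\begin{prop}\label{prop:conv}
For every $\kappa\in\Z_d$ and $w\geq r$, the numbers $H_k(w)$ converge as $k\to\kappa$ in $\Z_d$ with $k\geq0$ an integer.
\end{prop}

\begin{proof}
Write $\kappa=\sum_{i\geq0}j_id^i$ and $k_i=\lfloor k/d^i\rfloor$. Call the level $i$ \emph{$\eta$-good} if $H_{k_i}\geq\eta$ for all $k\equiv\kappa\pmod{d^{i+2}}$.

\emph{Step 1.} Suppose that, for some $\eta>0$, infinitely many levels are $\eta$-good. Take $m$ and $\vartheta$ from \eqref{eq:window}, and choose $\eta$-good levels $i_1\geq m$ and $i_{p+1}\geq i_p+m$. Let $k,k'\equiv\kappa\pmod{d^{i_p+2}}$. At level $i_p$ the distance between the two functions is bounded in terms of $\eta$. On the way to level $0$ it never increases, and \eqref{eq:window} applies $p$ times. Hence $\dist(H_k,H_{k'})=O(\vartheta^p)$, which proves convergence.

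By Lemma~\ref{lem:size}(c), this settles every $\kappa$ except those whose digits are eventually equal to some $j\neq0$. Assume from now on that $j_i=j\neq0$ for $i\geq i_0$, with $i_0$ minimal. Let $G_L=\Phi_j^LH_0$, which is $H_k$ for the integer $k$ consisting of $L$ digits $j$. If an integer $k$ ends in exactly $L\geq1$ digits $j$, then
\begin{equation}\label{eq:shadow}
\dist(H_k,G_L)\leq C,\qquad \dist(G_L,G_{L+1})\leq C .
\end{equation}
For $L=1$ this follows from Lemma~\ref{lem:size}, and in general from Lemma~\ref{lem:interp}.

\emph{Step 2.} Suppose that $\gamma(G_L)$ does not tend to $0$. We show that it is bounded below, in the spirit of Ca\l{}ka's theorem on non-expanding maps (see \cite{LN}). There is $\eta>0$ with $G_L,G_{L+1}\geq\eta$ for infinitely many $L$. By \eqref{eq:window}, the non-increasing sequence $\dist(G_L,G_{L+1})$ tends to $0$. The family \eqref{eq:normal} is normal, so a subsequence of these $G_L$ converges with respect to $\dist$ to an admissible $G$. Then $\Phi_jG=G$, and therefore $\dist(G_L,G)$ is bounded. So $\inf_L\gamma(G_L)>0$. By \eqref{eq:shadow}, all levels $i\geq i_0$ are $\eta'$-good for some $\eta'>0$, and Step 1 applies.

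\emph{Step 3.} Suppose that $\gamma(G_L)\to0$. By \eqref{eq:shadow}, the set $Z_*$ which Lemma~\ref{lem:size}(b) attaches to $G_L$ is the same for all large $L$. Let $\Crit''=\Crit\cap T^{-1}(Z_*)$ and $\Crit'=\Crit\setminus\Crit''$. Both sets are non-empty and $|\Crit'|=j$. Put $\pi(z)=\prod_{c\in\Crit'}(z-c)$.

Let $k$ run through a sequence tending to $\kappa$. By \eqref{eq:shadow}, $\gamma(H_{k_{i_0}})\to0$. After passing to a subsequence, we have for every $i\geq i_0$ the pointwise limits
\[ H_{k_i}\to F_i\ \text{ on }S\setminus Z_*,\qquad H_{k_i}/\gamma(H_{k_{i_0}})\to F_i\ \text{ on }Z_* . \]
Uniformly in $i$, we have $F_i(w)\asymp|w|$ on $S\setminus Z_*$, and the values of $F_i$ on $Z_*$ are positive and mutually comparable. We pass to the limit in $H_{k_i}=\Phi_jH_{k_{i+1}}$ using Lemma~\ref{lem:finite}(b) and (c). There are positive constants $\alpha_i,\alpha_i'$ such that
\begin{align*}
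\frac{\alpha_i}{F_i(w)}&=\frac{|T'(w)|}{\pi(w)^2F_{i+1}(T(w))}+\sum_{c\in\Crit'}\frac{|T''(c)|}{\pi'(c)^2\,|w-c|\,F_{i+1}(T(c))}&&(w\in S\setminus Z_*),\\
\alpha_i'F_i(w)&=\frac{\pi(w)^2F_{i+1}(T(w))}{|T'(w)|}+\sum_{c\in\Crit''}\frac{\pi(c)^2F_{i+1}(T(c))}{|T''(c)|\,|w-c|}&&(w\in Z_*).
\end{align*}
In each formula, every term indexed by a critical point is at least $C^{-1}$ times the whole right side. For large $|w|$ this holds because the first term of the first formula is $O(|w|^{-1-2j})$.

Let $(\tilde F_i)$ be another such limit. Put $\varphi_i=F_i/\tilde F_i$ on $S\setminus Z_*$ and $\varphi_i=\tilde F_i/F_i$ on $Z_*$. On either set, $\varphi_i(w)$ is a constant multiple of a weighted average of values of $\varphi_{i+1}$, and one value, independent of $w$, has weight at least $C^{-1}$. Hence $\chi_i=\sup\varphi_i/\inf\varphi_i-1$, computed on that set, satisfies $\chi_i\leq(1-C^{-1})\chi_{i+1}$. As $\chi_i$ is bounded, $\chi_{i_0}=0$. Since $F_{i_0}(w)/|w|\to1$ at infinity and $\min_{Z_*}F_{i_0}=1$, we get $F_{i_0}=\tilde F_{i_0}$. So $F_{i_0}$ does not depend on the sequence.

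If $i_0=0$, we are done. Otherwise let $j'=j_{i_0-1}\neq j$, and apply Lemma~\ref{lem:finite}(c) to the numerator and denominator of $\Phi_{j'}H_{k_{i_0}}(w)$. If $j'<j$, both converge to positive limits. If $j'>j$, both do so after division by $\gamma(H_{k_{i_0}})$. Thus $H_{k_{i_0-1}}$ converges pointwise on $S$ to a positive function determined by $F_{i_0}$. The finitely many remaining maps $\Phi_{j_i}$ preserve such convergence.
\end{proof}

\section{Jacobi matrices for real Julia sets}\label{sec:Main}

If $a$ and $b$ are continuous functions on $\Z_d$ and $\kappa\in\Z_d$, let $J_\kappa$ be the symmetric tridiagonal operator on $\ell^2(\Z)$ with entries $(J_\kappa)_{l,l}=b_{\kappa+l}$ and $(J_\kappa)_{l-1,l}=a_{\kappa+l}$. These operators form the \emph{hull}.

\begin{theorem}\label{thm:main}
Let $T$ be a real polynomial of degree $d\geq2$ whose Julia set $E$ is real and is not an interval. Let $a_k,b_k$ be the Jacobi coefficients of the equilibrium measure $\mu$ of $E$, with $a_0=0$.
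\begin{enumerate}[(a)]
\item The sequences $a_k$ and $b_k$ extend to continuous functions on $\Z_d$. In particular, $J(\mu)$ is limit periodic.
\item If $T$ is expanding, there are $C>0$ and $\theta<1$ such that
\[ |a_k-a_{k'}|+|b_k-b_{k'}|\leq C\theta^n\qquad\text{whenever }k\equiv k'\pmod{d^n}. \]
Moreover, $\|J(\tr^{*n}\sigma)-J(\mu)\|\leq C\theta^n$ for every probability measure $\sigma$ with infinite support in the convex hull of $E$.
\item If $T$ is expanding, then every $J_\kappa$ has spectrum $E$, and its spectrum is purely singular continuous.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Proposition~\ref{prop:conv} and Vitali's theorem, the functions \eqref{eq:normal} converge locally uniformly on $\RS\setminus I$ as $k\to\kappa$. Hence $b_k$ and $a_k^2$ converge. This gives the continuous extension. A continuous function on $\Z_d$ is a uniform limit of functions of period $d^n$.

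(b) Now $Z=\emptyset$, so all admissible functions are at least $r-\xi$ and lie within distance $C$ of each other. Let $\sigma,\sigma'$ be probability measures on $I$ with infinite support. Propositions~\ref{prop:ren} and~\ref{prop:contr} and Lemma~\ref{lem:interp} give $\theta<1$ such that
\begin{equation}\label{eq:exp}
\dist\big(H^{\tr^{*n}\sigma}_{d^ns+l},H^{\tr^{*n}\sigma'}_{d^ns'+l}\big)\leq C\theta^n\dist\big(H^\sigma_s,H^{\sigma'}_{s'}\big)\qquad(0\leq l<d^n).
\end{equation}
The coefficients are recovered from
\begin{equation}\label{eq:recover}
b_k=-\lim_{w\to+\infty}w\log\frac{H_k(w)}{w},\qquad a_k^2=H_{k-1}(r)\big(r-b_k-H_k(r)\big),
\end{equation}
where for $k=0$ the last bracket vanishes and we put $H_{-1}(r)=1$. So $b_k$ and the bracket are Lipschitz functions of $H_k$ with respect to $\dist$. For $k\equiv k'\pmod{d^n}$ we conclude that
\[ |a_k(\tr^{*n}\sigma)^2-a_{k'}(\tr^{*n}\sigma')^2|+|b_k(\tr^{*n}\sigma)-b_{k'}(\tr^{*n}\sigma')|\leq C\theta^n . \]
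Both assertions follow from $\tr^*\mu=\mu$, with $\sqrt\theta$ in place of $\theta$.

(c) The map $\kappa\mapsto J_\kappa$ is norm continuous, and $J_{\kappa+1}$ is unitarily equivalent to $J_\kappa$. So all $J_\kappa$ have the same spectrum. The operator $J_0$ has $J(\mu)$ as a direct summand and is a strong limit of shifts of $J(\mu)$, so this spectrum is $E$. The Julia set of an expanding map has Lebesgue measure zero in $\R$. It therefore suffices to exclude eigenvalues.

Suppose that $J_\kappa\psi=x_0\psi$ with $\psi\neq0$. Put $f_n=(T^n-T^n(x_0))^2$, so that $0\leq f_n\leq4\xi^2$ on $E$. Let $A$ be the matrix $f_n(J(\mu))$. We prove two estimates which are uniform in $n$.

The first is
\begin{equation}\label{eq:flat}
a_k^2\,|A_{k,k}-A_{k-1,k-1}|+|a_{k+1}A_{k,k+1}-a_kA_{k-1,k}|\leq C\theta^n\qquad(k\geq1).
\end{equation}
Let $f(x)=(x-T^n(x_0))^2$, and let $\sigma_t$ be the probability measure proportional to $e^{tf}\mu$. Then $\tr^{*n}\sigma_t$ is proportional to $e^{tf_n}\mu$. By \eqref{eq:var} and \eqref{eq:chr},
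\[ \frac{\dd}{\dd t}\log H_s^{\sigma_t}(w)=\int f\cdot\bigg(\frac{|R_s(w)|}{|w-\cdot|}\Big(P_s-\frac{P_{s+1}}{R_s(w)}\Big)^2-P_s^2\bigg)\frac{\dd\sigma_t}{h_s}, \]
where all quantities refer to $\sigma_t$. By \eqref{eq:adm} and $h_{s+1}\leq\xi^2h_s$, this is $O(1/|w|)$. Hence $\dist(H_s^{\sigma_t},H_s^\mu)\leq C|t|$. By \eqref{eq:exp} and \eqref{eq:recover}, the derivatives of $a_k(e^{tf_n}\mu)^2$ and $b_k(e^{tf_n}\mu)$ at $t=0$ are $O(\theta^n)$. By \eqref{eq:var}, the former equals $a_k^2(A_{k,k}-A_{k-1,k-1})$. The coefficient of $z^k$ in $P_{k+1}$ is $-(b_0+\cdots+b_k)$. Differentiating the orthogonality of $P_{k+1}$ and $P_k$ therefore shows that the derivative of $b_0+\cdots+b_k$ is $a_{k+1}A_{k,k+1}$. This proves \eqref{eq:flat}.

The second estimate is
\begin{equation}\label{eq:lower}
A_{k,k}\geq C^{-1}\qquad(k\geq D=d^n).
\end{equation}
The polynomial $T^n-T^n(x_0)$ is monic of degree $D$. We expand its product with $P_k$ in orthogonal polynomials and keep the terms of degrees $k\pm D$. This gives
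\[ A_{k,k}\geq h_{k+D}/h_k+h_k/h_{k-D}. \]
Write $k=Ds+l$ with $0\leq l<D$. Proposition~\ref{prop:ren}, applied to $T^n$, gives $h_k=h_s\,h_{l-1}(\beta_s)$, where $\beta_s$ is formed from $T^n$ and $H_s$. Any two admissible functions are comparable, so $\beta_{s\pm1}\asymp\beta_s$ uniformly in $n$. By monotonicity of $h_{l-1}$ we get $A_{k,k}\geq C^{-1}(a_{s+1}^2+a_s^2)$. One of $s$ and $s+1$ has a non-zero last digit $j$. By Proposition~\ref{prop:ren} for $T$, the corresponding $a^2$ has the form $h_{j-1}(\beta)/h_{j-2}(\beta)$, which is bounded below by Lemma~\ref{lem:finite}(a). This proves \eqref{eq:lower}.

Since $f_n$ is a polynomial, letting $k\to\kappa$ in $\Z_d$ with $k\to\infty$ transfers both estimates to $f_n(J_\kappa)$. Let $B$ be a weak limit point of these uniformly bounded operators, and write $\alpha_l=a_{\kappa+l}$. Then $B$ commutes with $J_\kappa$, $B\psi=0$ and $B_{l,l}\geq C^{-1}$. By \eqref{eq:flat}, the diagonal part of $B$ commutes with $J_\kappa$, and $\alpha_{l+1}B_{l,l+1}$ is independent of $l$. Also $\inf_l\alpha_l=0$, because $a_0=0$ and $\kappa+\Z$ is dense in $\Z_d$.

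We show by induction on $i\geq1$ that $B_{l,l+i}=0$ for all $l$. The product
\[ \alpha_{l+1}\cdots\alpha_{l+i}\,B_{l,l+i} \]
is independent of $l$. For $i=1$ we have just seen this. For $i\geq2$, the off-diagonal part of $B$ commutes with $J_\kappa$. By the inductive hypothesis, the $(l,l+i-1)$ entry of this relation reads $\alpha_lB_{l-1,l+i-1}=\alpha_{l+i}B_{l,l+i}$, which gives the assertion. As $\inf_l\alpha_l=0$, the product is zero. If none of $\alpha_{l+1},\ldots,\alpha_{l+i}$ vanishes, then $B_{l,l+i}=0$. If one of them vanishes, then $J_\kappa$ splits there, and again $B_{l,l+i}=0$.

Thus the symmetric operator $B$ is diagonal with entries at least $C^{-1}$. This contradicts $B\psi=0$.
\end{proof}

\begin{rem}
When $T$ has critical points on $E$, the proof gives no rate in (a), and we make no claim about point spectrum.
\end{rem}

We close with two examples.

\begin{example}
The polynomial $T(z)=z^2-\lambda$ is expanding with real Julia set for all $\lambda>2$. Here
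\[ (\Phi_0H)(w)=\frac{H(w^2-\lambda)+H(-\lambda)}{|w|},\qquad (\Phi_1H)(w)=\frac{H(w^2-\lambda)}{(\Phi_0H)(w)} . \]
All three parts of Theorem~\ref{thm:main} apply, however close $\lambda$ is to $2$.
\end{example}

\begin{example}
Let $T(z)=z(z-\alpha)^2$ with $\alpha\geq3$. Then $I=[0,\alpha+1]$, and the critical values are $0$ and $4\alpha^3/27$. The critical point $\alpha$ lies on the Julia set, so $T$ is never expanding. For $\alpha=3$ the Julia set is $[0,4]$ and $J(\mu)$ is not limit periodic. For every $\alpha>3$ it is limit periodic.
\end{example}

\end{document}
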